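# Periodic automorphisms, Lagrangian fibres, and the missing label problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Panyushev and Yakimova attached a Poisson-commutative algebra to every periodic automorphism of a reductive Lie algebra. We show that, for the corresponding involutions, its quantisation splits every irreducible $GL_N$-module canonically into irreducible $O_N$-modules or $Sp_N$-modules. We also prove an isotropy theorem for the fibres of the classical algebra, valid for all periodic automorphisms. It implies the index and maximality conjectures of Panyushev and Yakimova. It also gives labelling operators of uniformly bounded spectral multiplicity for all subgroups of maximal rank, and polynomial Liouville integrability of geodesic flows on large classes of homogeneous spaces.

## 1. Introduction

Let $\mathfrak g$ be a complex reductive Lie algebra, $\vartheta$ an automorphism of order $m$, and $\zeta$ a primitive $m$-th root of unity. Write $\mathfrak g=\bigoplus_{j=0}^{m-1}\mathfrak g_j$, where $\vartheta=\zeta^j$ on $\mathfrak g_j$. Let $\varphi_s$ act on $\mathfrak g_j$ by $s^j$. For $\xi\in\mathfrak g^*$ put
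$$\xi(s)=\xi\circ\varphi_s=\xi_0+s\xi_1+\dots+s^{m-1}\xi_{m-1}.$$
By [PY1], the coefficients of $\Phi(\xi(s))$, for $\Phi\in\mathcal S(\mathfrak g)^{\mathfrak g}$, generate a Poisson-commutative algebra $\mathcal Z_\times(\mathfrak g,\vartheta)\subset\mathcal S(\mathfrak g)^{\mathfrak g_0}$. Its quantum counterpart is a commutative algebra $\mathcal A(\mathfrak g,\vartheta)\subset\mathcal U(\mathfrak g)^{\mathfrak g_0}$, a one-point cyclotomic Gaudin algebra in the sense of Vicedo and Young [VY]. We construct it in §5.

Such algebras are wanted for two purposes. They should produce integrable systems, and they should supply the "missing labels" that distinguish repeated summands in a branching problem. We prove results of both kinds.

Call $\mathfrak h\subset\mathfrak g$ **accessible** if there is a chain
$$\mathfrak g=\mathfrak g^0\supset\mathfrak g^1\supset\dots\supset\mathfrak g^r=\mathfrak h$$
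in which $\mathfrak g^{i+1}$ is the fixed subalgebra of a periodic automorphism $\vartheta_i$ of $\mathfrak g^i$. Fix such a chain. Let $\mathcal Z(\mathfrak g,\mathfrak h)$ be generated by all $\mathcal Z_\times(\mathfrak g^i,\vartheta_i)$ and $\mathcal S(\mathfrak h)^{\mathfrak h}$. Let $\mathcal A(\mathfrak g,\mathfrak h)$ be generated by all $\mathcal A(\mathfrak g^i,\vartheta_i)$ and $\mathcal U(\mathfrak h)^{\mathfrak h}$. The $i$-th algebra commutes with $\mathfrak g^{i+1}$, so these are respectively Poisson-commutative and commutative.

Every reductive subalgebra of maximal rank is accessible. Indeed, its root system $\Psi\subset\Delta$ satisfies $\mathbb Z\Psi\cap\Delta=\Psi$ [BdS]. If $\Psi\ne\Delta$, a nontrivial finite-order character of $\mathbb Z\Delta/\mathbb Z\Psi$ gives the first step, and we induct. Applying $-1$ to a Cartan subalgebra shows that $0$ is accessible too.

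### Results

**Theorem A.** *Let $K=O_N$ or $Sp_N$, and let $\vartheta$ be the corresponding involution of $\mathfrak{sl}_N$. The algebra $\mathcal A(\mathfrak{sl}_N,\vartheta)$ is diagonalisable on every irreducible rational $GL_N$-module $V$, and each joint eigenspace is an irreducible $K$-module. In particular, its spectrum on every space $\operatorname{Hom}_K(W,V)$ is simple.*

Combined with the Gelfand–Tsetlin construction, this gives an orthogonal basis of $V$ adapted to $GL_N\supset O_N\supset O_{N-1}\supset\cdots$, canonical up to scalars.

Put $b(\mathfrak g,\mathfrak h)=\frac12(\dim\mathfrak g+\operatorname{rk}\mathfrak g-\dim\mathfrak h+\operatorname{rk}\mathfrak h)$. This bounds the transcendence degree of every Poisson-commutative subalgebra of $\mathcal S(\mathfrak g)^{\mathfrak h}$ [MY, Prop. 1.1].

**Theorem B.** *Let $\mathfrak h$ be accessible.*

1. *We have $\operatorname{trdeg}\mathcal Z(\mathfrak g,\mathfrak h)=b(\mathfrak g,\mathfrak h)$ and $\mathcal Z(\mathfrak g,\mathfrak h)\subset\operatorname{gr}\mathcal A(\mathfrak g,\mathfrak h)$.*
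2. *There is a constant $\nu$, depending only on the chain, with the following property. For all finite-dimensional irreducible modules $V$ of $\mathfrak g$ and $W$ of $\mathfrak h$, every joint eigenspace of $\mathcal A(\mathfrak g,\mathfrak h)$ in $\operatorname{Hom}_{\mathfrak h}(W,V)$ has dimension at most $\nu$.*

**Theorem C.**

1. *For every chain ending in $0$ and every coadjoint orbit, all nonempty fibres of $\mathcal Z(\mathfrak g,0)$ on that orbit are Lagrangian.*
2. *Let $H_c\subset G_c$ be compact connected Lie groups. The geodesic flow of a normal metric on $G_c/H_c$ is Liouville integrable, by real analytic integrals polynomial in the momenta, in each of these cases:*
   - *(a) $\mathfrak h_c$ is reached from $\mathfrak g_c$ by a chain of periodic automorphisms, all of which except possibly the last are involutions. This includes the compact generalised symmetric spaces of every order.*
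   - *(b) $\operatorname{rk}H_c=\operatorname{rk}G_c$, and $(\mathfrak g_c,\mathfrak h_c)$ has no factor $(\mathfrak e_8,\mathfrak{su}_3^{\oplus4})$.*

Let $\mathfrak g_{(0)}$ be the contraction that keeps $[\mathfrak g_i,\mathfrak g_j]$ for $i+j<m$ and sets it to zero otherwise. A *good generating system* is a set of free homogeneous generators $\Phi_i$ of $\mathcal S(\mathfrak g)^{\mathfrak g}$ for which the leading coefficients in $s$ of the $\Phi_i(\xi(s))$ are algebraically independent.

**Theorem D.**

1. *For every $\vartheta$, $\operatorname{ind}\mathfrak g_{(0)}=\operatorname{rk}\mathfrak g$.*
2. *Suppose that $\mathfrak g$ is semisimple, $\vartheta$ admits a good generating system, and the singular set of $\mathfrak g_{(0)}^*$ has codimension at least $2$. Then $\mathcal Z(\mathfrak g,\mathfrak g_0)$ is a maximal Poisson-commutative subalgebra of $\mathcal S(\mathfrak g)^{\mathfrak g_0}$. It therefore equals both the algebra $\tilde{\mathcal Z}$ of [PY1, §5] and $\operatorname{gr}\mathcal A(\mathfrak g,\mathfrak g_0)$.*

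### Previous work

*Spectra.* Simple spectrum was known for Gaudin algebras on tensor product multiplicity spaces [R2], and for shift of argument algebras, including restriction to Levi subalgebras [FFR, HKRW]. The labelling problem for $GL_N\supset O_N$ has been studied extensively for $N=3$; see [JMPW, JZ]. We know of no earlier simple spectrum theorem for general $N$ in either case of Theorem A, nor of a uniform bound in the generality of Theorem B.

*Integrability.* Polynomial integrability for every $G_c/H_c$ is the Mishchenko–Fomenko conjecture for homogeneous spaces; see [BJ2, Conjecture 6.1]. Known cases include spherical and almost spherical pairs, Stiefel manifolds and adjoint orbits [BJ1, MP], the spaces $SO(n)/\prod SO(k_i)$ and related suborbits [DGJ, M], and Ledger–Obata spaces [J].

*Index and maximality.* Theorem D(1) was suggested in [PY1] and is Conjecture 3.1 of [PY2]. It was known for $m\le3$, when $\mathfrak g_1$ contains a regular element, for $\mathfrak{so}_N$ and $G_2$, for inner automorphisms of $\mathfrak{sl}_N$, and in further special cases listed in [PY2]. It is still a hypothesis in [PY3]. Theorem D(2) proves the conjecture at the end of [PY1, §5].

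We do not prove simple spectrum for general symmetric pairs. The exception in Theorem C(2b) concerns only the reality of the integrals.

## 2. The isotropy theorem

The argument here is in the spirit of Ginzburg's proof that the global nilpotent cone is Lagrangian [G]. Fix a connected reductive group $G$ with Lie algebra $\mathfrak g$, and a Borel subgroup $B$ with Lie algebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$.

Let $F\supset\mathbb C$ be an algebraically closed field with two $\mathbb C$-linear derivations $\partial_1,\partial_2$, not necessarily commuting. Their common field of constants $F_0$ is algebraically closed. The main example is $F=\overline{\mathbb C(Z)}$ for an irreducible variety $Z$; derivations are then tangent vectors at the generic point of $Z$.

Call $\xi\in\mathfrak g^*(F)$ *isospectral* if $\Phi(\xi)\in F_0$ for all $\Phi\in\mathcal S(\mathfrak g)^{\mathfrak g}$. Each fibre of the adjoint quotient is a finite union of orbits, so such a $\xi$ is $G(F)$-conjugate to a point of $\mathfrak g^*(F_0)$. Hence $\partial_i\xi=\operatorname{ad}^*(p_i)\xi$ for some $p_i\in\mathfrak g(F)$. Set
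$$\omega(\xi)=\omega_{\mathfrak g}(\xi)=\xi([p_1,p_2]).$$
This is the Kirillov–Kostant form evaluated on $\partial_1\xi,\partial_2\xi$. It has the following properties:

- It is independent of the $p_i$ and unchanged by extension of $F$.
- It lies in any subfield over $\mathbb C$ containing the coordinates of $\xi$ and $\partial_i\xi$.
- It is invariant under $G(F_0)$ and $\operatorname{Aut}\mathfrak g$.
- It vanishes on $\mathfrak g^*(F_0)$, and $\omega(c\xi)=c\,\omega(\xi)$ for $c\in F_0$.

When convenient, we identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form.

**Lemma 2.1.** *Let $x$ be isospectral, $g\in G(F)$, and $a_i=g^{-1}\partial_i g$. Then*
$$\omega(\operatorname{Ad}(g)x)-\omega(x)=\Omega_{g,x}(\partial_1,\partial_2):=(x,[a_1,a_2])+(a_1,\partial_2x)-(a_2,\partial_1x).$$

*Proof.* If $\partial_i x=[q_i,x]$, take $p_i=\operatorname{Ad}(g)(a_i+q_i)$ and expand. ∎

Note that $\Omega=-d(x,g^{-1}dg)$ is the canonical symplectic form on $T^*G$. The next fact is classical; compare [CG, §3.3].

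**Lemma 2.2.** *If $x\in\mathfrak b(F)$ is isospectral, then $\omega(x)=0$.*

*Proof.* The $\mathfrak t$-component of $x$ is algebraic over $F_0$, hence constant. Thus $\partial_i x\in\mathfrak n(F)$, and $\Omega_{g,x}=0$ for $g\in B(F)$. So $\omega$ is $B(F)$-invariant on isospectral elements of $\mathfrak b(F)$.

By the Bruhat decomposition, $x=\operatorname{Ad}(b_1\dot w b_2)c$ with $b_i\in B(F)$, $\dot w\in G(\mathbb C)$ and $c\in\mathfrak b(F_0)$. Therefore
$$\omega(x)=\omega(\operatorname{Ad}(\dot w b_2)c)=\omega(\operatorname{Ad}(b_2)c)=\omega(c)=0.\qquad∎$$

**Lemma 2.3.** *Let $x(s)\in\mathfrak g(F)[s]$ have degree at most $d$, and suppose $\Phi(x(s))\in F_0[s]$ for every invariant $\Phi$. Then there is $P\in F[s]$ of degree at most $d$ such that $\omega(x(c))=P(c)$ for all $c\in F_0$.*

*Proof.* Extend the derivations to $\overline{F(s)}$ by $\partial_i s=0$. Then $x(s)$ is isospectral. Put $P=\omega(x(s))\in F(s)$.

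Fix any $c\in F$. Embed $F(s)$ in the algebraically closed field of Puiseux series over $F$ in $\tau=s-c$, and let $R$ be its valuation ring. The derivations extend as
$$\partial_i=\partial_i'-(\partial_i c)\,\frac d{d\tau},$$
where $\partial_i'$ acts on coefficients.

Over the Puiseux field, $x(s)$ lies in a Borel subalgebra. Since $G/B$ is proper and $G\to G/B$ is Zariski locally trivial, we can write
$$x(s)=\operatorname{Ad}(g)y,\qquad g\in G(R),\quad y\in\mathfrak b(R).$$
Lemmas 2.1 and 2.2 give $P=\Omega_{g,y}(\partial_1,\partial_2)$.

This expression is bilinear and alternating in the derivations, so $d/d\tau$ occurs at most once in each surviving term. The $\partial_i'$ preserve $R$, while $d/d\tau$ sends $R$ to series of order strictly greater than $-1$. Thus $\operatorname{ord}_\tau P>-1$. Since $P$ is rational in $s$, it has no pole at $c$. Hence $P\in F[s]$.

If $c\in F_0$, then $\partial_i=\partial_i'$ commutes with the reduction $R\to F$. Reducing the formula for $P$ and using the two lemmas again gives $P(c)=\omega(x(c))$.

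Finally, apply what we have proved to $s^dx(1/s)$. It shows that $s^dP(1/s)$ is a polynomial, so $\deg P\le d$. ∎

**Theorem 2.4.** *Let $\xi\in\mathfrak g^*(F)$.*

1. *If every element of $\mathcal Z_\times(\mathfrak g,\vartheta)$ takes a value in $F_0$ at $\xi$, then $\omega_{\mathfrak g}(\xi(c))=\omega_{\mathfrak g_0}(\xi_0)$ for all $c\in F_0$.*
2. *If every element of $\mathcal Z(\mathfrak g,\mathfrak h)$ takes a value in $F_0$ at $\xi$, then $\omega_{\mathfrak g}(\xi)=\omega_{\mathfrak h}(\xi|_{\mathfrak h})$.*

*Proof.* By Lemma 2.3, $\omega(\xi(c))=P(c)$ with $\deg P<m$. Since $\xi(\zeta c)=\xi(c)\circ\vartheta$, we have $P(\zeta s)=P(s)$. So $P$ is constant, equal to $\omega_{\mathfrak g}(\xi_0)$.

In the equation $\partial_i\xi_0=\operatorname{ad}^*(p_i)\xi_0$ we may average $p_i$ over the powers of $\vartheta$. Thus $\xi_0$ is isospectral for $\mathfrak g_0$, and $\omega_{\mathfrak g}(\xi_0)=\omega_{\mathfrak g_0}(\xi_0)$. This proves (1). Taking $c=1$ at each step of the chain gives (2). ∎

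## 3. Index, transcendence degree and maximality

We use the Jordan–Kronecker theorem [T] in the following form. Let $\pi_w=\pi'+w\pi''$ be a pencil of skew forms on a finite-dimensional $F$-space. The space has a decomposition $E_J\oplus E_K$, orthogonal for every $\pi_w$, such that:

- $\pi_w|_{E_J}$ is nondegenerate for all but finitely many $w$;
- the rank of $\pi_w|_{E_K}$ is independent of $w\in F$.

**Proof of Theorem D(1).** Let $F=\overline{\mathbb C(\mathfrak g^*)}$ and let $\xi$ be the generic point. The formula
$$\pi_{s^m}(x,y)=\xi\bigl(\varphi_s^{-1}[\varphi_sx,\varphi_sy]\bigr)$$
defines a pencil linear in $w=s^m$. Its corank is $\operatorname{rk}\mathfrak g$ for $w\in\mathbb C^\times$, and $\operatorname{ind}\mathfrak g_{(0)}$ for $w=0$. It suffices to show that $\pi_0|_{E_J}$ is nondegenerate.

Call $s\in\mathbb C^\times$ good if $\pi_{s^m}|_{E_J}$ is nondegenerate. For good $s$, the differential at $\xi$ of $\Phi(\xi(s^{-1}))$ lies in $\ker\pi_{s^m}\subset E_K$. There are infinitely many good $s$, so $d_\xi\mathcal Z_\times\subset E_K$.

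Take $v_1,v_2\in E_K^\perp=E_J^*$, and let $\partial_i$ be the derivations with $\partial_i\xi=v_i$. They annihilate $\mathcal Z_\times$, so Theorem 2.4(1) applies.

For good $s$, put $\eta=\xi(s^{-1})$ and define $y_i\in E_J$ by $\pi_{s^m}(\,\cdot\,,y_i)=v_i$. Then $\partial_i\eta=\operatorname{ad}^*(\varphi_sy_i)\eta$, and therefore
$$\omega(\eta)=\pi_{s^m}(y_1,y_2)=v_2(y_1).$$
The left side is independent of $s$. Since $v_1,v_2$ are arbitrary, the inverse of $\pi_{s^m}|_{E_J}$ is independent of $s$. Hence $\pi_w|_{E_J}$ is a constant nondegenerate form, also at $w=0$. ∎

**Remark (Elashvili's conjecture).** The same argument gives a case-free proof of $\operatorname{ind}\mathfrak g^e=\operatorname{rk}\mathfrak g$ for all $e\in\mathfrak g^*$, a theorem previously proved with case analysis; see [CM]. Use the pencil $\pi_s=(e+s\xi)([\cdot,\cdot])$. For $v_i\in E_J^*$ as above, Lemma 2.3 shows that $\omega(e+s\xi)=s^2v_2(y_1)$ has degree at most one and vanishes at $s=0$. Thus $\pi_s|_{E_J}$ is $s$ times a nondegenerate form. So $E_J\subset\mathfrak g^e(F)$ has codimension $\operatorname{rk}\mathfrak g$, and $\xi([\cdot,\cdot])$ is nondegenerate on it. This gives $\operatorname{ind}\mathfrak g^e\le\operatorname{rk}\mathfrak g$. The reverse inequality is Vinberg's.

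**Lemma 3.1.** *Let $Z$ be either $\mathfrak g^*$ or an irreducible hypersurface whose reduced equation belongs to $\mathcal Z(\mathfrak g,\mathfrak h)$. At the generic point $\xi$ of $Z$,*
$$\dim d_\xi\mathcal Z(\mathfrak g,\mathfrak h)\ge b(\mathfrak g,\mathfrak h).$$

*Proof.* Let $F=\overline{\mathbb C(Z)}$, and let $E\subset\mathfrak g^*(F)$ be the annihilator of these differentials. Every $v\in E$ is tangent to $Z$, so it defines a derivation of $F$. It is also tangent to the orbit of $\xi$, and $v|_{\mathfrak h}$ is tangent to the orbit of $\xi|_{\mathfrak h}$.

Give the sum of these two tangent spaces the difference of their symplectic forms. By Theorem 2.4(2), the subspace $\{(v,v|_{\mathfrak h}):v\in E\}$ is isotropic. Hence
$$2\dim E\le(\dim\mathfrak g-\operatorname{rk}\mathfrak g)+(\dim\mathfrak h-\operatorname{rk}\mathfrak h),$$
which is the assertion. ∎

Taking $Z=\mathfrak g^*$ proves the first statement of Theorem B(1).

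**Proof of Theorem D(2).** Put $b=b(\mathfrak g,\mathfrak g_0)$. By Theorem D(1), the following results of [PY1] apply.

- The algebra $\mathcal Z_\times$ has $b$ free homogeneous generators, of which $\operatorname{rk}\mathfrak g_0$ lie in $\mathcal S(\mathfrak g_0)^{\mathfrak g_0}$ (Lemma 4.5, and Theorem 4.6 with its proof).
- Any divisor along which $\dim d_\xi\mathcal Z_\times<b$ is the preimage of a $G_0$-stable divisor in $\mathfrak g_0^*$ (Lemma 5.3). Here $G_0$ is the connected subgroup with Lie algebra $\mathfrak g_0$.

Replace those $\operatorname{rk}\mathfrak g_0$ generators by basic invariants of $\mathfrak g_0$. We obtain $b$ homogeneous generators of $\mathcal Z(\mathfrak g,\mathfrak g_0)$, necessarily algebraically independent.

Suppose their differentials are dependent along an irreducible divisor. By the second result, its equation is a semi-invariant in $\mathcal S(\mathfrak g_0)$. Since $\mathfrak g_0$ is reductive, it is an invariant. This contradicts Lemma 3.1.

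So the differentials are independent outside codimension two. By [PPY, Theorem 1.1], homogeneous polynomials with this property generate an algebraically closed subalgebra of $\mathcal S(\mathfrak g)$. Any Poisson-commutative extension inside $\mathcal S(\mathfrak g)^{\mathfrak g_0}$ is algebraic, by the bound $b$, and is therefore trivial. The algebra $\tilde{\mathcal Z}$ is such an extension, and §5 shows that $\operatorname{gr}\mathcal A(\mathfrak g,\mathfrak g_0)$ is one too. ∎

## 4. Integrability

**Proof of Theorem C(1).** Apply Theorem 2.4(2), with $\mathfrak h=0$, at the generic point of a component of a fibre. The component is isotropic. A Poisson-commutative algebra on the orbit has transcendence degree at most half the dimension of the orbit. So the component has at least half that dimension, and is Lagrangian. ∎

**Proof of Theorem C(2a).** Let $G,H$ be the complexifications. Choose a second chain, from $\mathfrak g_c$ to $0$, consisting of involutions. This is possible because every nonzero compact Lie algebra has a nontrivial involution.

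On $T^*(G/H)=G\times_H\mathfrak h^\perp$, let $\mathcal F$ be generated by
$$[g,\xi]\mapsto a(\xi),\quad a\in\mathcal Z(\mathfrak g,\mathfrak h),\qquad\text{and}\qquad [g,\xi]\mapsto a'(\operatorname{Ad}^*(g)\xi),\quad a'\in\mathcal Z(\mathfrak g,0).$$
These are reductions of commuting $H$-invariant functions on $T^*G$, so they Poisson commute. They include the Hamiltonian of every normal metric.

At the generic point of a component of a fibre, lifted to $G\times\mathfrak h^\perp$, Theorem 2.4 gives
$$\omega(\xi)=0=\omega(\operatorname{Ad}^*(g)\xi).$$
By Lemma 2.1 the fibre is isotropic. Hence $\mathcal F$ contains $\dim G/H$ algebraically independent functions.

The real locus $T^*(G_c/H_c)$ is Zariski dense, so it remains to show that $\mathcal F$ is stable under complex conjugation. Let $\xi$ be real. At an involutive step, $\overline{\xi(s)}=\xi(\bar s)$. At the last step of the chain to $\mathfrak h$, we have $\xi_0=0$ and $\bar\xi_j=\xi_{m-j}$, so
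$$\overline{\xi(s)}=\bar s^{\,m}\,\xi(1/\bar s).$$
In both cases, conjugation permutes the coefficients of $\Phi(\xi(s))$ for real homogeneous $\Phi$. Thus $\mathcal F$ is generated by real-valued functions. ∎

**Proof of Theorem C(2b).** Let $\Psi\subset\Delta$ be the root systems. If $\mathbb Z\Delta/\mathbb Z\Psi$ has a character of order two, pass to the fixed subalgebra of that involution and repeat. Eventually the quotient is finite of odd order.

Now consider each irreducible component of $\Delta$ separately. By [BdS], the maximal proper closed subsystems of full rank and odd index are
$$A_2\subset G_2,\quad 2A_2\subset F_4,\quad 3A_2\subset E_6,\quad A_2+A_5\subset E_7,\quad A_8,\ 2A_4,\ A_2+E_6\subset E_8.$$
Each is the fixed system of an inner automorphism of order $3$ or $5$.

A system of type $A$ has no proper closed subsystem of full rank. So the only proper, nonmaximal possibility is $4A_2\subset E_8$. An $E_8$ component must have been present from the start, and this case is excluded. One further automorphism, chosen on each simple factor, therefore reaches $\mathfrak h_c$. Now (2a) applies. ∎

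## 5. Quantisation and bounded multiplicity

We give a direct version of the construction of [VY], with the formulas needed later.

Let $\hat{\mathfrak g}$ be the central extension of $\mathfrak g((\tau))$ with cocycle $\operatorname{Res}\kappa(da,b)$, where $\kappa$ is $-\frac12$ times the Killing form. Put $\mathfrak g_-=\tau^{-1}\mathfrak g[\tau^{-1}]$, and give $x[-k]=x\tau^{-k}$ weight $k$. The vacuum module is $\mathbb V=\mathcal U(\mathfrak g_-)|0\rangle$. Its translation operator $T$ satisfies $T|0\rangle=0$ and $[T,a(\tau)]=-a'(\tau)$.

By Feigin and Frenkel [FF], $\mathfrak z=\mathbb V^{\mathfrak g[[\tau]]}$ is a graded, $T$-stable, commutative subalgebra of $\mathcal U(\mathfrak g_-)$. For each homogeneous invariant $\Phi$ of degree $d$, it contains an element $S_\Phi$ of weight $d$ whose symbol is obtained from $\Phi$ by $x\mapsto x[-1]$.

Let $\mathfrak R$ be the Lie algebra of rational $\mathfrak g$-valued functions satisfying
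$$a(\zeta t)=\vartheta a(t),\qquad a(\infty)=0.$$
For $u\ne0$, let $\mathfrak R_u$ consist of those with poles only where $t^m=u^m$. It is spanned by
$$x_u^{(k)}=\frac{\partial_u^{k-1}x_u}{(k-1)!},\qquad x_u=\frac{m\,t^ju^{m-1-j}}{t^m-u^m}\,x\qquad(x\in\mathfrak g_j,\ k\ge1).$$
In the coordinate $\tau=t-u$,
$$x_u^{(k)}=x\tau^{-k}+\sum_{i\ge0}c_i\,u^{-k-i}x\tau^i,\tag{5.1}$$
with constants $c_i$ depending on $j,k$. Thus $\mathfrak g((\tau))=\mathfrak R_u\oplus\mathfrak g[[\tau]]$.

The cocycle vanishes on $\mathfrak R_u$, since the $m$ residues of $\kappa(da,b)$ are equal and sum to zero. Hence each $v\in\mathbb V$ equals $v_u|0\rangle$ for a unique $v_u\in\mathcal U(\mathfrak R_u)$.

**Lemma 5.1.**

1. *If $v$ has weight $d$, then $v_u$ is a finite linear combination, with coefficients independent of $u$, of terms*
$$u^{-j}(x^1)_u^{(k_1)}\cdots(x^r)_u^{(k_r)},\qquad j\ge0,\quad j+\textstyle\sum k_i=d.\tag{5.2}$$
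*The part with $j=0$ is obtained from $v$ by replacing $x[-k]$ with $x_u^{(k)}$.*
2. *Termwise differentiation gives $\partial_uv_u=(Tv)_u$.*
3. *The map $S\mapsto S_u$ is an algebra homomorphism on $\mathfrak z$. Its image is fixed by every inner automorphism of $\mathfrak g$ commuting with $\vartheta$.*

*Proof.* Part (1) follows from (5.1) by induction on $d$.

For (2), the operators on $\mathbb V[u^{\pm1}]$ satisfy $[\partial_u+T,x_u^{(k)}]=kx_u^{(k+1)}$. Apply $\partial_u+T$ to $v=v_u|0\rangle$.

For (3), right multiplication by $S'\in\mathfrak z$ is the $\hat{\mathfrak g}$-endomorphism of $\mathbb V$ sending $|0\rangle$ to $S'$. Hence $S_uS'_u|0\rangle=SS'|0\rangle$. Invariance follows from uniqueness, since inner automorphisms fix $\mathfrak z$. ∎

For $u^m\ne0,1$, evaluation at $t=1$ is a homomorphism $\mathfrak R_u\to\mathfrak g$. Let $S(u)$ be the image of $S_u$, and define
$$\mathcal A(\mathfrak g,\vartheta)=\{S(u):S\in\mathfrak z\}\subset\mathcal U(\mathfrak g)^{\mathfrak g_0}.$$
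This is a commutative algebra. Each $S(u)$ is a rational function of $u$ with values in a finite-dimensional space, and by Lemma 5.1(2) all its derivatives at the chosen point lie in the algebra. Consequently the algebra is independent of $u$ and contains every Laurent coefficient of $S(u)$ at every point of $\mathbb P^1$.

Evaluation sends $x_u$ to $\frac{mu^{m-1}}{1-u^m}\varphi_u^{-1}x$. So the symbol of $S_\Phi(u)$ is a nonzero multiple of $\Phi(\xi(u^{-1}))$. It follows that $\mathcal Z_\times\subset\operatorname{gr}\mathcal A(\mathfrak g,\vartheta)$, which completes Theorem B(1).

**Proof of Theorem B(2).** Extend the chain from $\mathfrak h$ to $0$. Let $\Lambda\subset\mathfrak g^*$ be the common zero set of the homogeneous elements of positive degree in $\mathcal Z(\mathfrak g,0)$. Consider
$$\tilde\Lambda=\{[g,x]\in G\times_B\mathfrak n:\operatorname{Ad}(g)x\in\Lambda\}\subset T^*(G/B).$$
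On each component, $\omega(x)=0$ by Lemma 2.2, and $\omega(\operatorname{Ad}(g)x)=0$ by Theorem 2.4. Lemma 2.1 shows that $\tilde\Lambda$ is isotropic, so $\dim\tilde\Lambda\le\dim G/B$.

Its fibre over a general point of $G/B$ is therefore a finite cone, hence $\{0\}$. We may thus choose $\mathfrak b$ with $\Lambda\cap\mathfrak b^\perp=\{0\}$. By the graded Nakayama lemma, $\mathcal S(\mathfrak g/\mathfrak b)$ is generated as a $\mathcal Z(\mathfrak g,0)$-module by a finite number $\nu$ of homogeneous elements.

The right $\mathcal U(\mathfrak g)$-module $V^*$ is generated by a $\mathfrak b$-eigenvector. Its associated graded module for the PBW filtration is a quotient of $\mathcal S(\mathfrak g/\mathfrak b)$. Hence $V^*$ is generated by $\nu$ elements over $\mathcal A(\mathfrak g,0)$. A joint eigenspace in $V$ is dual to $V^*/V^*\mathfrak m$ for a maximal ideal $\mathfrak m$ of codimension one, so it has dimension at most $\nu$.

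Finally, choose a joint eigenvector $w\in W$ of $\mathcal A(\mathfrak h,0)$. Evaluation at $w$ embeds each joint eigenspace of $\mathcal A(\mathfrak g,\mathfrak h)$ in $\operatorname{Hom}_{\mathfrak h}(W,V)$ into one of $\mathcal A(\mathfrak g,0)$ in $V$. ∎

## 6. Simple spectrum

We use two published theorems, for simple $\mathfrak g$.

**(R)** [R1, Theorem 1(2)]. The algebra $\mathfrak z$ is the centraliser in $\mathcal U(\mathfrak g_-)$ of $Q=\sum_a x_a[-1]^2$, where $(x_a)$ is an orthonormal basis.

**(FFR)** [FFR, Theorem B and the proof of Corollary 2]. For $\chi\in\mathfrak g$, consider the homomorphism
$$x[-k]\mapsto z^{-k}x+\delta_{k1}(\chi,x).$$
Write the image of $S\in\mathfrak z$ of weight $d$ as $\sum_{p=0}^d z^{p-d}S_\chi^{[p]}$, with $S_\chi^{[p]}$ homogeneous of degree $p$ in $\chi$. Let $f$ be the sum of the negative simple root vectors. Then the operators $S_f^{[p]}$ generate every finite-dimensional irreducible module from its highest weight vector.

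We first prove diagonalisability. We then deform the action to one with a cyclic vector, adapting Rybnikov's method for tensor products [R2]. In the symplectic case $\mathfrak g_1$ contains no regular nilpotent element. We overcome this by letting the deformation act on an auxiliary module over a Weyl algebra.

### 6.1. Diagonalisability

**Lemma 6.1.** *If $\mathfrak g$ is simple and $m=2$, then $\mathcal A(\mathfrak g,\vartheta)$ is diagonalisable, with orthogonal eigenspaces, on every finite-dimensional module.*

*Proof.* Choose a $\vartheta$-stable compact form. Let $*$ be the antilinear anti-involution of $\mathcal U(\mathfrak g)$ equal to $-1$ on it. For real $u\ne0,\pm1$, the rule $a^*(t)=a(\bar t)^*$ defines an anti-involution of $\mathcal U(\mathfrak R_u)$ compatible with evaluation at $1$.

Choose the $x_a$ to be $*$-fixed eigenvectors of $\vartheta$. By (5.1), $Q_u$ differs from $\sum_a(x_a)_u^2$ by a scalar. Its centraliser is therefore $*$-stable.

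Filter $\mathcal U(\mathfrak R_u)$ by giving $x_u^{(k)}$ its pole order $k$. The associated graded algebra is $\mathcal U(\mathfrak g_-)$, and the leading term of $S_u$ is $S$ for homogeneous $S$. By (R), any element commuting with $Q_u$ has its leading term $S$ in $\mathfrak z$. Subtracting $S_u$ and inducting shows that the centraliser is exactly $\{S_u:S\in\mathfrak z\}$.

Thus $\mathcal A(\mathfrak g,\vartheta)$ is commutative and $*$-stable. It acts by commuting normal operators for any Hermitian product invariant under the compact form. ∎

### 6.2. The deformation

Let $\mathfrak g=\mathfrak{sl}_N$, $(x,y)=\operatorname{tr}xy$, and $i'=N+1-i$. Define
$$\vartheta(E_{ij})=-\varepsilon_i\varepsilon_jE_{j'i'}.$$
In the orthogonal case all $\varepsilon_i=1$. In the symplectic case $N=2n$, and $\varepsilon_i$ is $1$ for $i\le n$ and $-1$ for $i>n$. Write $\mathfrak k=\mathfrak g_0$, $\mathfrak p=\mathfrak g_1$ and $\mathcal A=\mathcal A(\mathfrak g,\vartheta)$. Put
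$$h=\tfrac12\operatorname{diag}(N-1,N-3,\dots,1-N)\in\mathfrak k,\qquad f=\sum_iE_{i+1,i}=f_0+f_1,$$
with $f_0\in\mathfrak k$ and $f_1\in\mathfrak p$.

In the orthogonal case $f_0=0$. Set $Y=\mathbb C$ and $X=f$, and omit all terms involving $y_i$ below.

In the symplectic case $f_0=E_{n+1,n}$. Set $Y=\mathbb C[y_1,\dots,y_{n-1}]$ and
$$X=f_1+\sum_{i<n}\bigl(y_iA_i-\partial_{y_i}B_i\bigr),\qquad A_i=E_{i,n}+E_{n+1,i'},\quad B_i=E_{n+1,i}-E_{i',n}.$$
Then $X\in\mathfrak p\otimes\operatorname{End}Y$. For $x,x'\in\mathfrak p$, the relation $x_{ij}=\varepsilon_i\varepsilon_jx_{j'i'}$ gives
$$(X,x)=(f_1,x)+2\sum_{i<n}(x_{ni}y_i-x_{i,n+1}\partial_{y_i}),$$
$$(f_0,[x,x'])=2\sum_{i<n}(x_{ni}x'_{i,n+1}-x_{i,n+1}x'_{ni}).$$

So in both cases $[(X,x),(X,x')]=2(f_0,[x,x'])$. Expand $a\in\mathfrak R$ at infinity as $a_1t^{-1}+a_2t^{-2}+\cdots$, with $a_1\in\mathfrak p$ and $a_2\in\mathfrak k$. The commutator identity says that
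$$\psi(a)=\tfrac12(X,a_1)+\tfrac12(f_0,a_2)$$
is a representation of $\mathfrak R$ on $Y$.

Let $\mathfrak R_u$ act on $M=V\otimes Y$ by $a(1)\otimes1+1\otimes\psi(a)$. Explicitly,
$$x_u\longmapsto\frac{x}{1-u}-\frac{\vartheta x}{1+u}+(X+uf_0,x).\tag{6.1}$$
Let $S^\psi(u)$ be the image of $S_u$, and put $\mathcal C=\{S^\psi(u):S\in\mathfrak z\}$. As in §5, this is a commutative algebra containing all Laurent coefficients of the $S^\psi(u)$.

Grade $V$ and $\mathfrak g$ by the eigenvalues of $-h$, so that $\deg E_{ij}=i-j$. For $0<\epsilon\le1$, put $\deg y_i=n-i+\epsilon$. The part of $M$ below any given degree is then finite-dimensional.

For homogeneous $x$, each summand of (6.1), or of its $u$-derivatives, has degree $\deg x$ plus an *excess*:

| Summand | Excess |
|---|---|
| an operator on $V$ | $0$ |
| $(f_1+uf_0,x)$ | $1$ |
| $y_i(A_i,x)$ | $\epsilon$ |
| $\partial_{y_i}(B_i,x)$ | $1-\epsilon$ |

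Since $S_u$ is $h$-invariant, we may choose its monomials (5.2) with $\sum\deg x^i=0$. After substituting (6.1), the degree of each term is the sum of its excesses.

### 6.3. A cyclic vector

**Lemma 6.2.** *If $v$ is a highest weight vector of $V$, then $M=\mathcal C(v\otimes1)$.*

*Proof.* Take $\epsilon=1$. All excesses are $0$ or $1$, and the excess-one part of (6.1) is $(\chi(u),x)$, where
$$\chi(u)=f_1+uf_0+\sum_iy_iA_i.$$
Let $\operatorname{gr}\mathcal C$ be the algebra spanned by the top-degree components of elements of $\mathcal C$. We find two families of operators in it.

First, let $S\in\mathfrak z$ have weight $d$. A term of $S^\psi(u)$ of degree $p$ has $p$ factors of excess one, and these are regular at $u=1$. By (5.2), its pole order there is at most $d-p$. To contribute to the coefficient of $(1-u)^{p-d}$, it must have $j=0$, those $p$ factors must have $k_i=1$, and every other factor must contribute $x^i(1-u)^{-k_i}$. Terms of degree greater than $p$ cannot contribute. Hence this coefficient has degree at most $p$, with degree-$p$ component $S_{\chi(1)}^{[p]}$. Thus
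$$S_{\chi(1)}^{[p]}\in\operatorname{gr}\mathcal C.$$

Second, the constant Laurent coefficient of $S_\Phi^\psi(u)$ at $u=0$ has degree at most $d=\deg\Phi$, with degree-$d$ component $\Phi(\chi(0))$. In the symplectic case, $\chi(0)$ consists of two companion blocks, and
$$\det(\lambda-\chi(0))=\Bigl(\lambda^n-\sum_{i<n}y_i\lambda^{i-1}\Bigr)^2.$$
Solving successively for $y_{n-1},\dots,y_1$ shows that the coefficients generate $Y$. So $\operatorname{gr}\mathcal C$ contains multiplication by every $y_i$.

Therefore $(\operatorname{gr}\mathcal C)(v\otimes1)$ is a graded $Y$-submodule of $M$. Modulo the $y_i$, the operators $S_{\chi(1)}^{[p]}$ become $S_f^{[p]}$. By (FFR), the submodule surjects onto $M/\sum y_iM=V$. By the graded Nakayama lemma it equals $M$. Induction on degree now gives $\mathcal C(v\otimes1)=M$. ∎

**Lemma 6.3.** *The lowest nonzero graded piece of any joint eigenspace of $\mathcal A$ in $V$ is one-dimensional.*

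*Proof.* Eigenspaces are graded because $\mathcal A$ commutes with $h$. Fix $u$, and regard $V$ and $M$ as $\mathfrak z$-modules through $S(u)$ and $S^\psi(u)$. Let $V_\sigma$ be the eigenspace for a character $\sigma$ of $\mathfrak z$, and let $V_\sigma[q]$ be its lowest nonzero piece.

Now take $\epsilon=\frac12$. Every summand of (6.1) coming from $\psi$ has positive excess, so
$$S^\psi(u)=S(u)\otimes1+\text{operators of positive degree}.$$
The subspace $M_{>q}$ is therefore a submodule. The quotient $\bar M=M/M_{>q}$ is finite-dimensional, and it is cyclic by Lemma 6.2.

On the successive quotients of the degree filtration of $\bar M$, the action is by $S(u)\otimes1$. As all $y_i$ have positive degree, $\sigma$ occurs only in degree $q$, on $V_\sigma[q]\otimes1$. This space is a submodule of $\bar M$, and by Lemma 6.1 it is the entire generalised $\sigma$-eigenspace.

It is thus a direct summand of a cyclic module, hence cyclic. Since $\mathfrak z$ acts on it by scalars, it has dimension one. ∎

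### 6.4. Proof of Theorem A

As $u\to\infty$, the value of $x_u$ at $t=1$ is $-2x/u+O(u^{-3})$ for $x\in\mathfrak k$, and $O(u^{-2})$ for $x\in\mathfrak p$. By Lemma 5.1, for $\Phi$ of degree $d$,
$$\lim_{u\to\infty}u^dS_\Phi(u)\in\mathcal A\cap\mathcal U(\mathfrak k)^K,$$
and its degree-$d$ symbol is $(-2)^d\Phi|_{\mathfrak k}$. The coefficients of the characteristic polynomial generate $\mathcal S(\mathfrak k)^K$ for both $K=O_N$ and $K=Sp_N$. Hence $\mathcal U(\mathfrak k)^K\subset\mathcal A$.

This subalgebra separates the $K$-conjugacy classes of finite-dimensional irreducible $\mathfrak k$-modules. Each eigenspace $V_\sigma$ is $K$-stable by Lemma 5.1(3). So, as a $\mathfrak k$-module, it has one of the forms
$$W^{\oplus r}\qquad\text{or}\qquad(W\oplus W')^{\oplus r},$$
where $W$ is irreducible and, in the second case, $W'\not\simeq W$ is its conjugate under $O_N$.

Every graded piece of $V_\sigma$ has dimension divisible by $r$, so Lemma 6.3 gives $r=1$. In either case $V_\sigma$ is an irreducible $K$-module. Together with Lemma 6.1, this proves the theorem. ∎
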